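\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cond}{cond}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

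\begin{document}

\title{Jannsen's conjecture for almost all cyclic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take $p$ to be an odd prime and $T$ to be a finitely ramified $p$-adic representation of $G_{\QQ}$. We assume that $T/pT$ is irreducible and that some element of $G_{\QQ(\mu_p)}$ acts on it as a nontrivial scalar. We prove that, for $100\%$ of the Dirichlet characters $\chi$ of order $p$, the second Tate--Shafarevich group of $T(j)\otimes\chi$ is finite for every integer $j$ at once. In particular, Jannsen's vanishing conjecture holds at $p$ for almost all degree $p$ twists of an abelian variety with large mod $p$ image. We make no assumption of automorphy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an odd prime $p$. For a finite set of primes $\Sigma$, write $G_\Sigma$ for the Galois group of the maximal extension of $\QQ$ unramified outside $\Sigma$ and $\infty$. If $A/\QQ$ is an abelian variety and $\Sigma$ contains $p$ and the bad primes of $A$, then Jannsen's conjecture for $A$ at $p$ asserts that
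\[H^2\big(G_\Sigma,\, V_pA(j)\big) = 0 \quad\text{for every integer } j \ne 0, 1.\]
The following is the simplest case of our results.

\begin{thm*}
Take $A/\QQ$ to be a principally polarized abelian variety of dimension $g$ whose mod $p$ Galois image contains $\mathrm{Sp}_{2g}(\FF_p)$. For a cyclic field $K$ of degree $p$, write $A^K$ for the kernel of the trace map $\mathrm{Res}_{K/\QQ}A \to A$. Then Jannsen's conjecture holds for $A^K$ at $p$ for $100\%$ of the fields $K$, ordered by conductor.
\end{thm*}

In its general form, the conjecture concerns a smooth projective variety $Y$ over a number field, and it predicts that $H^i(\overline{Y}, \QQ_p(n))$ has no $H^2$ when $n > i+1$ or $2n < i+1$ \cite[Conjecture 1]{Jan}. For $i = 0$, this is a theorem of Soul\'e when $n \ge 2$ \cite{Sou}, Leopoldt's conjecture when $n = 0$, and a conjecture of Schneider when $n < 0$ \cite{Sch}. For an elliptic curve over $\QQ$, Kato proved that the second Iwasawa cohomology group is a torsion module \cite[Theorem 12.4]{Kato}. This gives the vanishing for all but finitely many $j$, but it does not identify the exceptions.

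In families of twists, the closest earlier work is that of Smith. He found the distribution of $2^\infty$-Selmer groups in certain quadratic twist families \cite{Smi17}, and he later treated degree $p$ twists of a general Galois module under hypotheses on its torsion \cite{Smi22}. Results of this kind address one Tate twist at a time. That is not enough for Jannsen's conjecture, since the exceptional $j$ could move with the field, and a countable union of sets of density zero can have density one. Our main theorem handles all $j$ together. Its statement needs some notation.

\begin{defn*}
Take $S_0$ to be a finite set of primes containing $p$, and take $T$ to be a free $\Z_p$-module of finite rank with a continuous action of $G_{S_0}$. We call $T$ \emph{admissible} if $W = T/pT$ is irreducible and some element of $G_{\QQ(\mu_p)}$ acts on $W$ as a scalar in $\FF_p^\times$ other than $1$.

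Fix a primitive $p^{th}$ root of unity $\zeta$, and put $\OO = \Z_p[\zeta]$ and $\varpi = \zeta - 1$. Given a character $\chi: G_\QQ \to \langle \zeta\rangle$, put $T_\chi = T \otimes \OO(\chi)$ and
\[\Sha^2(T_\chi) = \ker\Big(H^2(G_\Sigma, T_\chi) \to \bigoplus_{v \in \Sigma} H^2(\QQ_v, T_\chi)\Big),\]
where $\Sigma$ is the union of $S_0$ and the primes ramified in $\chi$. Densities of sets of characters are taken among the characters of order $p$, ordered by conductor.
\end{defn*}

\begin{thm}
\label{thm:main}
Take $T$ to be admissible. Then, for a set of characters $\chi$ of density one, the group $\Sha^2(T(j)_\chi)$ is finite for every integer $j$.
\end{thm}

Every abelian variety falls under this theorem after a quadratic twist, so long as $p$ is large.

\begin{cor}
\label{cor:AV}
Take $A/\QQ$ to be an abelian variety. Jannsen's conjecture holds for $A^K$ at $p$ for $100\%$ of the cyclic fields $K$ of degree $p$ in each of the following cases:
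\begin{enumerate}
\item $T_pA$ is admissible.
\item $A$ is the twist of an arbitrary abelian variety $A_0$ by a quadratic character ramified at some good prime of $A_0$, and $p$ lies outside a finite set depending on $A$.
\end{enumerate}
\end{cor}

The first case contains the theorem we opened with. We derive Theorem \ref{thm:main} from a bound for a single representation whose constants depend only on its reduction. Write $W^* = \Hom(W, \mu_p)$, write $u$ for the dimension of the $-1$ eigenspace of complex conjugation on $W$, and put
\[h = \dim \Hom_{G_\QQ}(W^*, W), \qquad \varrho = \frac{p^{h/2 - u}}{p-1}.\]
If $h > 0$, then $W \cong W^*$ and $\End_{G_\QQ} W$ is a field, so $h \le \dim W = 2u$. We therefore always have $\varrho \le 1/(p-1)$.

\begin{thm}
\label{thm:decay}
Take $T$ to be admissible, and take $k \ge 0$. Then the set of $\chi$ with $\varpi^k \Sha^2(T_\chi) \ne 0$ has upper density at most $p^{h/2}\varrho^k$.
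\end{thm}

For one $T$, this is a statement of the same kind as those in \cite{Smi22}. We prove it directly because we need it for every Tate twist, including those that are self-dual only modulo a power of $p$. The Tate twists of $T$ fall into fewer than $p^m$ classes modulo $p^m$, while $p^m\OO = \varpi^{m(p-1)}\OO$, so the bound is small enough to be summed over the classes. The same count works in families of higher dimension.

\begin{thm}
\label{thm:def}
Take $T$ to be admissible. Assume that $H^0(\QQ_v, W^*) = 0$ for all $v \in S_0$ and that
\[\big|H^1(G_{S_0}, \End W)\big| \cdot \varrho^{p-1} < 1.\]
Then, for a set of $\chi$ of density one, $\Sha^2(T'_\chi)$ is finite for every representation $T'$ of $G_{S_0}$ over $\Z_p$ that lifts $W$.
\end{thm}

These are density results, and they do not prove Jannsen's conjecture for any variety chosen in advance. They do not cover $p = 2$ or reducible $W$. They also stop short of showing that the associated Iwasawa module is finite, since we do not exclude zeros of its characteristic series outside $\Z_p$.

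As in \cite{Smi17, Smi22}, we arrange the twists into grids and study alternating sums over cubes, which turn out to be given by Frobenius elements. We vary only \emph{silent} primes, in the terminology of Mazur and Rubin \cite{MR18}. Such primes have no local cohomology, so a single matrix over a group ring presents $\Sha^2$ at every point of a grid. Section \ref{sec:alg} builds this matrix using the Selmer complexes of Nekov\'a\v{r} \cite{Nek}, in the manner of \cite{MR05}. Its main result is Proposition \ref{prop:cube}, which plays the part of Smith's governing expansions. The proof is a calculation of a Bockstein map of the type studied in \cite{LLSWW}.

The fields produced by this proposition can have discriminants much larger than the primes we vary. In Section \ref{sec:frob}, we use a large sieve to show that the Chebotarev density theorem still applies to all but a sparse set of them; see \cite{PTW, LOS} for general results of this type. In Section \ref{sec:box}, we cut the set of characters into grids and use the box norm to pass from cubes to grids. We collect these results to prove the main theorems in Section \ref{sec:proofs}.

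\section{Algebraic tools}
\label{sec:alg}

Until Section \ref{sec:proofs}, we fix an admissible $T$ and an integer $k \ge 1$. Our conventions are as follows.
\begin{itemize}
\item $[k]$ is the set $\{1, \dots, k\}$, and $G_v$ is a decomposition group at the prime $v$. We write $M^*$ for $\Hom(M, \mu_{p^\infty})$ and $\langle\,,\rangle$ for the evaluation pairing.
\item $F$ is the field $\QQ(W, \mu_p)$, and $\gamma$ is an element of $\Gal(F/\QQ(\mu_p))$ acting on $W$ as a nontrivial scalar. It is central in $\Gal(F/\QQ)$, and its order divides $p-1$. Its fixed field is $F_0$.
\item We write $\mu_p$ additively, and we use $\zeta$ to identify it with $\FF_p$ as a module for $G_{\QQ(\mu_p)}$. For a nonzero integer $n$, we write $\kappa_n: G_{\QQ(\mu_p)} \to \FF_p$ for the Kummer character of $n^{1/p}$.
\item For a prime $\fq$ of $\QQ(\mu_p)$ over a prime $q \equiv 1 \bmod p$, we write $\psi_\fq: G_\QQ \to \FF_p$ for the character given by the $p^{th}$ power residue symbol at $\fq$, so that
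\begin{equation}
\label{eq:kummer}
\psi_\fq(\Frob_v) = \kappa_v(\Frob_\fq) \quad\text{for } v \ne q.
\end{equation}
The $\zeta^{\psi_\fq}$ are the $p-1$ characters of order $p$ and conductor $q$.
\end{itemize}
Since $p$ is odd, the real place contributes no cohomology, and $G_\Sigma$ has $p$-cohomological dimension at most two whenever $p \in \Sigma$. We use local duality, the Poitou--Tate sequence, and the Euler characteristic formulas as they appear in \cite[Chapters VII and VIII]{NSW}.

\subsection{Silent primes}
We call a prime $q \notin S_0$ \emph{silent} if its Frobenius in $\Gal(F/\QQ)$ is $\gamma$. Such a prime is $1$ mod $p$.

\begin{lem}
\label{lem:silent}
Take $\Sigma \supseteq S_0$, and take $M$ to be a finite $G_\Sigma$-module whose composition factors are among $W$ and $W^*$.
\begin{enumerate}
\item If $q$ is silent, then $H^i(G_q, M) = 0$ for all $i$.
\item Adding silent primes to $\Sigma$ does not change $H^i(G_\Sigma, M)$.
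\item For $M = W$ or $W^*$, restriction from $H^1(G_\Sigma, M)$ to $\Hom(G_F, M)$ is injective, and $\dim H^1(G_\Sigma, M) \ll |\Sigma|$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $M$ is $W$ or $W^*$. Neither has a nonzero vector fixed by $\gamma$, so (1) follows from local duality and the Euler characteristic formula. In the Gysin sequence comparing $G_\Sigma$ with $G_{\Sigma \cup \{q\}}$, the local terms are the groups $H^i(\FF_q, M(-1))$. These have dimension at most $\dim W$, and they vanish for silent $q$. This gives (2) and the bound in (3). Finally, $\gamma$ is central and $\gamma - 1$ is invertible on $M$, so $H^1(\Gal(F/\QQ), M) = 0$.
\end{proof}

\begin{defn}
A \emph{grid} consists of a character $\chi_0: G_\QQ \to \langle\zeta\rangle$ and a product $P = P_1 \times \dots \times P_k$ of finite nonempty sets of primes of $\QQ(\mu_p)$. Writing $S$ for the union of $S_0$ and the primes ramified in $\chi_0$, we require the following:
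\begin{itemize}
\item Each member of each $P_i$ lies over a silent prime outside $S$, and no rational prime lies under two of the sets $P_i$.
\item For $v \in S$, the value $\psi_\fq(\Frob_v)$ is the same for all $\fq \in P_i$.
\end{itemize}
For $x \in P$, we put $\chi_x = \chi_0 \cdot \zeta^{\psi_{x_1} + \dots + \psi_{x_k}}$.
\end{defn}

For the rest of this section we fix a grid. We write $S'$ for the union of $S$ and the primes under the $P_i$, and we put $G = G_{S'}$.

\subsection{The matrix of a grid}
Choose a point $o \in P$, and put $L = T_{\chi_o}$. For $v \in S$, take $U_v$ to be the subcomplex of the continuous cochain complex $C^\bullet(G_v, L)$ formed by the $0$-cochains and the $1$-cocycles, and take $D_v$ to be the quotient by $U_v$. The terms of $D_v$ are torsion-free, we have $D_v^0 = 0$, and the only cohomology of $D_v$ is $H^2(G_v, L)$.

Suppose $R$ is either $\OO$ or a finite local $\OO$-algebra with residue field $\FF_p$. Suppose $\Psi: G \to R^\times$ is residually trivial and is trivial on $G_v$ for $v \in S$. We define
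\[C(R, \Psi) = \mathrm{Cone}\Big(C^\bullet\big(G, L \otimes_\OO R(\Psi)\big) \longrightarrow \bigoplus_{v \in S} D_v \otimes_\OO R\Big)[-1].\]
This is a complex of flat $R$-modules, and its formation commutes with change of $R$.

\begin{lem}
\label{lem:cone}
For $x \in P$, the complex $C(\OO, \chi_x/\chi_o)$ has cohomology $H^1(G, T_{\chi_x})$ in degree one, $\Sha^2(T_{\chi_x})$ in degree two, and zero elsewhere. The complex $C(\FF_p, 1)$ has cohomology only in degrees one and two. Its $H^1$ embeds in $H^1(G, W)$, and the dimensions $a$ and $b$ of its $H^1$ and $H^2$ satisfy
\[b + u \le a \ll |S|.\]
\end{lem}
\begin{proof}
Since $H^0(G, W^*) = 0$, the Poitou--Tate sequence shows that $H^2(G, T_{\chi_x})$ surjects onto the sum of the local groups $H^2$. The first claim then follows from the long exact sequence of the cone and Lemma \ref{lem:silent}.

Now reduce modulo $\varpi$. We have $H^0(G, W) = 0$, so the cohomology stays in degrees one and two. Since $D_v^0 = 0$, the $H^1$ embeds in $H^1(G, W) = H^1(G_S, W)$, and this bounds $a$. Finally,
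\[a - b = \operatorname{rank} H^1(G, T_{\chi_x}) - \operatorname{rank} \Sha^2(T_{\chi_x}),\]
which is at least $u$ by the global Euler characteristic formula.
\end{proof}

\begin{prop}
\label{prop:matrix}
For $U \subseteq [k]$, there is a function $\Phi_U$ from $\prod_{i \in U} P_i$ to the $b \times a$ matrices over $\OO/\varpi^{k+1}$ so that, for every $x \in P$, the module $\Sha^2(T_{\chi_x})/\varpi^{k+1}$ is the cokernel of
\begin{equation}
\label{eq:poly}
\Phi(x) = \sum_{U \subseteq [k]} \varpi^{|U|}\, \Phi_U(x_U).
\end{equation}
\end{prop}
\begin{proof}
Take a variable $t_\fq$ for each $\fq$ in each $P_i$, and put
\[\mathcal{R} = (\OO/\varpi^{k+1})[t_\fq]\big/\big((1 + t_\fq)^p - 1\big), \qquad \Psi = \prod_{i \le k}\, \prod_{\fq \in P_i} (1 + t_\fq)^{\psi_\fq - \psi_{o_i}}.\]
The ring $\mathcal{R}$ is Artinian and local, so $C(\mathcal{R}, \Psi)$ is a complex of free modules. Any such complex is the direct sum of a contractible complex and a complex whose differentials vanish modulo the maximal ideal. By Lemma \ref{lem:cone}, the latter has the form
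\begin{equation}
\label{eq:model}
\mathcal{R}^a \xrightarrow{\ \Phi\ } \mathcal{R}^b,
\end{equation}
placed in degrees one and two. We fix this decomposition, and we write the entries of $\Phi$ as polynomials of degree less than $p$ in each $t_\fq$.

Setting $t_{x_1}, \dots, t_{x_k}$ equal to $\varpi$ and the other variables equal to zero sends $\Psi$ to $\chi_x/\chi_o$. It therefore sends $\Phi$ to a matrix with cokernel $\Sha^2(T_{\chi_x})/\varpi^{k+1}$. To define $\Phi_U(x_U)$, collect the monomials of $\Phi$ involving exactly the variables $t_{x_i}$ with $i \in U$, divide by the product of these variables, and set each of them equal to $\varpi$.
\end{proof}

Given $x_i, x_i' \in P_i$ for $i \in U$, we write $\partial_U$ for the alternating sum over the corresponding cube; that is, $\partial_U$ is the composite of the operators $f \mapsto f(x_i') - f(x_i)$ for $i \in U$. Suppose $x_i \ne x_i'$ for all $i \le k$, and consider the map
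\begin{equation}
\label{eq:cubemap}
\mathcal{R} \longrightarrow \FF_p[y_1, \dots, y_k]/(y_1^2, \dots, y_k^2)
\end{equation}
that sends $t_{x_i'}$ to $y_i$, sends $t_{x_i}$ to $-y_i$, and kills $\varpi$ and the other variables. Under this map,
\begin{equation}
\label{eq:cubeimage}
\Psi \mapsto \prod_{i \le k}\big(1 + y_i(\psi_{x_i'} - \psi_{x_i})\big) \quad\text{and}\quad \Phi \mapsto \sum_{\emptyset \ne U \subseteq [k]} \partial_U \Phi_U \cdot \prod_{i \in U} y_i.
\end{equation}

\subsection{Degenerate pairs}
Take $M$ to be a finite $G$-module killed by $p$. A class in the compactly supported group $H^2_c(M)$ is represented by a $2$-cocycle $z$ on $G$ together with $1$-cochains $c_v$ on $G_v$ satisfying $dc_v = z|_{G_v}$ for $v \in S'$. Poitou--Tate duality \cite[Chapter 5]{Nek} states that $H^2_c(M)$ is dual to $H^1(G, M^*)$. The pairing of this class with a cocycle $w'$ is
\begin{equation}
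\label{eq:PT}
\sum_{v \in S'} \inv_v\big(c_v \cup w' - \beta\big) \in \FF_p,
\end{equation}
where $\beta$ is any $2$-cochain on $G$ with $d\beta = z \cup w'$.

The natural map from $H^2_c(W)$ to $H^2(C(\FF_p, 1)) = \FF_p^b$ is surjective, as the $U_v$ vanish above degree one and the silent primes have no cohomology. A linear form $\lambda$ on $\FF_p^b$ thus corresponds to a class $w_\lambda \in H^1(G, W^*)$, and $w_\lambda$ is nonzero if $\lambda$ is. By Lemma \ref{lem:cone}, we can also view any $w \in \FF_p^a$ as a class in $H^1(G, W)$.

\begin{defn}
We call the pair $(\lambda, w)$ \emph{degenerate} if
\[\big\langle w(\sigma), w_\lambda(\tau)\big\rangle = (-1)^{k-1} \big\langle w(\tau), w_\lambda(\sigma)\big\rangle \quad\text{for all } \sigma, \tau \in G_F.\]
We write $\delta_k$ for the dimension of the space of $\iota \in \Hom_{G_\QQ}(W^*, W)$ that satisfy $\langle \iota f, f'\rangle = (-1)^{k-1}\langle \iota f', f\rangle$ for all $f, f' \in W^*$.
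\end{defn}

Since $p$ is odd, we have $\delta_k + \delta_{k+1} = h$.

\begin{lem}
\label{lem:degen}
For $\lambda \ne 0$, at most $p^{\delta_k}$ choices of $w$ make $(\lambda, w)$ degenerate.
\end{lem}
\begin{proof}
The map $w_\lambda: G_F \to W^*$ is $G_\QQ$-equivariant, and it is nonzero by Lemma \ref{lem:silent}. As $W^*$ is irreducible, it is surjective. If $(\lambda, w)$ is degenerate, it follows that $w$ vanishes on the kernel of $w_\lambda$. So $w = \iota \circ w_\lambda$ on $G_F$, where $\iota$ lies in the space defining $\delta_k$. By Lemma \ref{lem:silent}, $\iota$ determines $w$.
\end{proof}

\subsection{Sums over cubes}
We have no formula for the top term $\Phi_{[k]}$ of \eqref{eq:poly}. Its alternating sums over suitable cubes, however, are governed by a field of bounded degree.

\begin{prop}
\label{prop:cube}
Take $(\lambda, w)$ to be a pair that is not degenerate. For $i < k$, choose $x_i, x_i' \in P_i$ over distinct rational primes, and write $S''$ for the union of $S$ and these $2k-2$ primes. Assume that
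\[\partial_U \Phi_U \equiv 0 \bmod \varpi \quad\text{for all nonempty } U \subseteq [k-1].\]
Then there is a Galois extension $E/\QQ$, unramified at the primes outside $S''$, so that $E/F$ is a $p$-extension of degree bounded in terms of $W$ and $k$. There is also an $\FF_p$-valued class function $\theta$ on the elements of $\Gal(E/\QQ(\mu_p))$ over $\gamma$ with the following properties:
\begin{enumerate}
\item For all $x_k, x_k' \in P_k$, we have
\[\lambda\big(\partial_{[k]}\Phi_{[k]}\big)w = \theta(\Frob_{x_k'}) - \theta(\Frob_{x_k}).\]
\item For some $\xi$ in the commutator subgroup of $G_F$, the difference $\theta(\sigma\xi) - \theta(\sigma)$ is a nonzero constant.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\Lambda = \FF_p[y_1, \dots, y_{k-1}]/(y_1^2, \dots, y_{k-1}^2)$ and $y = y_1 \cdots y_{k-1}$. Write $\psi_i = \psi_{x_i'} - \psi_{x_i}$. Take $M$ to be the twist of $W \otimes \Lambda$ by $\prod_{i < k}(1 + y_i\psi_i)$, and take $C_\Lambda$ to be the corresponding complex. Neither depends on $x_k$ or $x_k'$. By \eqref{eq:cubeimage} and our assumption, $\Phi$ vanishes over $\Lambda$. So \eqref{eq:model} identifies $H^1(C_\Lambda)$ with $\Lambda^a$ and $H^2(C_\Lambda)$ with $\Lambda^b$.

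The vector $w \in \FF_p^a \subseteq \Lambda^a$ is then represented by a cocycle $\tilde{w}: G \to M$ whose image in $D_v^1 \otimes \Lambda$ is zero for $v \in S$. Take $\tilde\lambda$ to be the linear form on $\Lambda^b$ that applies $\lambda$ to the coefficient of $y$. Its pullback to $H^2_c(M)$ is given by pairing with some cocycle $\tilde{w}': G \to M^*$. The reduction of $\tilde{w}$ to $W$ represents $w$, and the restriction of $\tilde{w}'$ to $yM \cong W$ represents $w_\lambda$. By Lemma \ref{lem:silent}, both cocycles factor through $G_{S''}$.

For $v \in S$, consider the class in $H^2_c(M)$ whose only nonzero entry is $c_v = \tilde{w}|_{G_v}$. It maps to zero in $H^2(C_\Lambda)$, so $\inv_v(\tilde{w} \cup \tilde{w}') = 0$. The same holds at silent primes. Since $\QQ$ has class number one, $H^2(G_{S''}, \mu_p)$ injects into the sum of its localizations. We may therefore choose a cochain $\alpha: G_{S''} \to \mu_p$ with
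\[d\alpha = \tilde{w} \cup \tilde{w}'.\]
This equation says that $G_{S''}$ acts on $\mu_p \oplus M^* \oplus \FF_p$ by
\[\sigma(s, f, t) = \big(\sigma s + \langle \tilde{w}(\sigma), \sigma f\rangle - t\alpha(\sigma),\ \ \sigma f + t\tilde{w}'(\sigma),\ \ t\big).\]
We take $E$ to be the field cut out by this action, with $v^{1/p}$ adjoined for each $v \in S'' - S$. It has the stated ramification and degree.

If $\sigma$ lies over $\gamma$, then $\sigma - 1$ is invertible on $M$ and $M^*$, and we define
\[\phi(\sigma) = \alpha(\sigma) - \big\langle (\sigma - 1)^{-1}\tilde{w}(\sigma),\, \tilde{w}'(\sigma)\big\rangle \in \mu_p.\]
A direct calculation shows that $\sigma - 1$ takes every vector $(s, f, 1)$ in the generalized $1$-eigenspace of $\sigma$ to $(-\phi(\sigma), 0, 0)$. It follows that $\phi$ factors through $\Gal(E/\QQ)$ and satisfies
\begin{equation}
\label{eq:equiv}
\phi(g\sigma g^{-1}) = g\,\phi(\sigma) \quad\text{for } g \in G_\QQ.
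\end{equation}

We turn to (1), where we may assume $x_k \ne x_k'$. Put $\psi = \psi_{x_k'} - \psi_{x_k}$; this character vanishes on $G_v$ for $v \in S$. The complex attached to \eqref{eq:cubemap} is an extension of $C_\Lambda$ by itself, and we compute its connecting map in two ways. In the model \eqref{eq:model}, the connecting map is the coefficient of $y_k$ in $\Phi$. By \eqref{eq:cubeimage}, the left side of (1) is then the value of $\tilde\lambda$ on the image of $w$.

On cochains, the connecting map takes $\tilde{w}$ to $\psi \cup \tilde{w}$, with zero local components. For $v \in S' - S$, Lemma \ref{lem:silent} gives $m_v \in M$ with $dm_v = \tilde{w}|_{G_v}$. The class then lifts to $H^2_c(M)$ with $c_v = 0$ for $v \in S$ and $c_v = -\psi \cup m_v$ otherwise. Taking $\beta = -\psi \cup \alpha$ in \eqref{eq:PT}, we find
\[\lambda\big(\partial_{[k]}\Phi_{[k]}\big)w = \sum_{v \in S' - S} \inv_v(\psi \cup \phi_v), \quad\text{where } \phi_v = \alpha - m_v \cup \tilde{w}'.\]
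Each $\phi_v$ is a homomorphism from $G_v$ to $\mu_p$ that does not depend on $\psi$.

If $v$ is in $S'' - S$, then $\psi$ is unramified at $v$, so the summand is $n_v\psi(\Frob_v)$ for some $n_v \in \FF_p$ independent of $\psi$. If $v$ is in $S' - S''$, then $\phi_v$ is unramified, so it is the Kummer class of an integer $n$ prime to $v$. It agrees with $\phi$ on the Frobenius of $G_v$, and \eqref{eq:equiv} then gives $\phi(\Frob_\fq) = \kappa_n(\Frob_\fq)$ for every $\fq$ over $v$. By local class field theory, $\inv_v(\psi_\fq \cup \phi_v)$ equals $\pm\phi(\Frob_\fq)$ for such $\fq$, with a sign fixed by conventions. It is zero for $\fq$ not over $v$. In light of \eqref{eq:kummer}, we have (1) with
\[\theta = \pm\phi + \sum_{v \in S'' - S} n_v\kappa_v.\]

For (2), write $F' = \QQ(M, \mu_p)$. On $G_{F'}$, the cocycles $\tilde{w}$ and $\tilde{w}'$ are equivariant homomorphisms. For $i < k$, choose $g_i$ in an inertia group over $x_i'$ with $\psi_i(g_i) = 1$. Then $g_i$ lies in $G_F$, and it is killed by $w$, by $w_\lambda$, and by the other $\psi_j$. Choose $\sigma, \tau \in G_F$ at which the condition for degeneracy fails. After multiplying them by powers of the $g_i$, we may assume they lie in $G_{F'}$.

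The element $g_i - 1$ acts as $y_i$ on $M$ and as $-y_i$ on $M^*$. So the iterated commutator $\sigma' = [g_1, [\dots, [g_{k-1}, \sigma]\dots]]$ satisfies
\[\tilde{w}(\sigma') = y\,\tilde{w}(\sigma) \quad\text{and}\quad \tilde{w}'(\sigma') = (-1)^{k-1}y\,\tilde{w}'(\sigma).\]
Take $\xi = [\sigma', \tau]$. This element is killed by $\tilde{w}$, by $\tilde{w}'$, and by every Kummer character. The equation for $d\alpha$ gives
\begin{align*}
\alpha(\xi) &= \big\langle \tilde{w}(\tau), \tilde{w}'(\sigma')\big\rangle - \big\langle \tilde{w}(\sigma'), \tilde{w}'(\tau)\big\rangle\\
&= (-1)^{k-1}\big\langle w(\tau), w_\lambda(\sigma)\big\rangle - \big\langle w(\sigma), w_\lambda(\tau)\big\rangle \ne 0.
\end{align*}
The same equation gives $\phi(g\xi) = \phi(g) + \alpha(\xi)$ for every $g$ over $\gamma$, and (2) follows.
\end{proof}

\section{Equidistribution of Frobenius elements}
\label{sec:frob}

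Fix $0 < \epsilon < 1$, and take $X$ to be large. Write $\mathscr{I}$ for the set of intervals
\[I = \big(Y,\ (1 + 1/\log X)Y\big] \quad\text{with}\quad Y = X^\epsilon(1 + 1/\log X)^j < X, \quad j \ge 0.\]
There are $O(\log^2 X)$ of them. We put
\[\eta = \exp\big(-(\log\log X)^3\big).\]
Unless we say otherwise, implicit constants may depend on $T$, $S_0$, $k$, $\epsilon$, and the integer $D$ below.

\begin{prop}
\label{prop:cheb}
Take $D \ge 1$. There is a set $\mathscr{E}$ of at most $\eta^{-O(1)}$ squarefree integers, each between $\exp((\log X)^{1/3})$ and $X^2$, for which the following holds.

Take $E/\QQ$ to be a Galois extension so that $E/F$ is a $p$-extension of degree at most $D$. Assume that the product of the primes outside $S_0$ that ramify in $E$ is at most $X^2$ and is not a multiple of any member of $\mathscr{E}$. Take $\Theta$ to be a class function on $\Gal(E/F_0)$ of mean zero with $|\Theta| \le 1$. Then, for $I \in \mathscr{I}$ with left endpoint $Y$,
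\[\sum_{\mathrm{N}\fp \in I} \Theta(\Frob_\fp) \ll \eta Y,\]
the sum being over the degree one primes of $F_0$ that are unramified in $E$.
\end{prop}

\begin{proof}
Consider the nontrivial irreducible representations $\rho$ of $G_{F_0}$ that factor through some Galois extension of $\QQ$ which is a $p$-extension of $F$ of degree at most $D$. Write $E_\rho$ for the least such extension and $N(\rho)$ for the product of the primes outside $S_0$ that ramify in it. The degree of $E_\rho$ is bounded, so its discriminant is at most $(2N(\rho))^{O(1)}$. Put $a_\rho(\fp) = \operatorname{tr}\rho(\Frob_\fp)$ if $\fp$ is prime to $S_0$ and $N(\rho)$, put $a_\rho(\fp) = 0$ otherwise, and extend $a_\rho$ multiplicatively to the squarefree ideals of $F_0$.

We call $\rho$ \emph{bad for} $I$ if $N(\rho) \le X^2$ and
\[\Big|\sum_{\mathrm{N}\fp \in I} a_\rho(\fp)\Big| > \eta Y.\]
Take $\mathscr{E}$ to be the set of $N(\rho)$ with $\rho$ bad for some $I$. Expanding $\Theta$ in irreducible characters gives the estimate of the proposition, since the ramified primes and the primes of higher degree contribute $O(Y^{1/2})$. It remains to check that $\mathscr{E}$ has the stated properties.

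Suppose first that $N(\rho) < \exp((\log X)^{1/3})$. Then $\log Y$ exceeds any fixed multiple of the square of the logarithm of the discriminant of $E_\rho$. In this range, the effective Chebotarev theorem of \cite{LO} bounds the sum by
\[O\big(Y^{\beta_0} + Y\exp(-c\sqrt{\log Y})\big),\]
where $c > 0$ and $\beta_0$ is the possible exceptional zero of the zeta function of $E_\rho$. By \cite[Theorem 3]{Sta}, a simple real zero of the zeta function of a normal field is a zero of the zeta function of a subfield of degree at most two. As $E_\rho/F$ has odd degree, that subfield lies in $F$. So $\beta_0$ is bounded away from $1$, and $\rho$ is not bad for large $X$.

To count the bad representations, note that the Galois group of $E_\rho E_{\rho'}$ over $F_0$ has a normal $p$-subgroup whose quotient is cyclic of order dividing $p-1$. It is thus supersolvable, and its irreducible representations are monomial. If $\rho$ and $\rho'$ are not isomorphic, $L(s, \rho \otimes \overline{\rho'})$ is then a product of entire Hecke $L$-functions. Suppose also that $N(\rho), N(\rho') \le X^2$. The Dirichlet series of $a_\rho\overline{a_{\rho'}}$ is this $L$-function times an Euler product that is holomorphic and $O(X)$ on $\operatorname{Re} s \ge 3/4$. Moving a contour to this line and using the convexity bound, we get
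\begin{equation}
\label{eq:offdiag}
\sum_{\fn} a_\rho(\fn)\overline{a_{\rho'}(\fn)}\, e^{-\mathrm{N}\fn/Z} \ll X^{C}Z^{3/4} \quad\text{for } Z \ge 2,
\end{equation}
where $C$ depends only on $F$ and $D$. For $\rho = \rho'$, a divisor bound shows that the sum is at most $Z(\log Z)^{O(1)}$ for large $Z$.

Now suppose that $B$ representations are bad for $I$. Choose an integer $m \ge 4(C+1)/\epsilon$, put $Z = Y^m$, and write $\mathscr{N}$ for the set of products of $m$ distinct primes with norm in $I$. This set has $O(Z)$ elements, each of norm $O(Z)$. We have
\[\Big(\sum_{\mathrm{N}\fp \in I} a_\rho(\fp)\Big)^m = m!\sum_{\fn \in \mathscr{N}} a_\rho(\fn) + O(Y^{m-1}).\]
For suitable complex numbers $c_\rho$ of absolute value one, it follows that
\[B\eta^m Z \ll \sum_{\fn \in \mathscr{N}} \Big|\sum_{\rho \text{ bad}} c_\rho a_\rho(\fn)\Big|.\]
We apply Cauchy's inequality, extend the sum to all squarefree $\fn$ with the weight $e^{-\mathrm{N}\fn/Z}$, and use \eqref{eq:offdiag}. This gives
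\[B^2\eta^{2m} \ll B(\log X)^{O(1)} + B^2X^{-1}.\]
So $B \le \eta^{-O(1)}$, and summing over $I$ bounds the size of $\mathscr{E}$.
\end{proof}

From here on, we take $D$ to be $p$ times the bound on $[E:F]$ in Proposition \ref{prop:cube}.

\section{Grids of characters}
\label{sec:box}

Write $\mathfrak{X}(X)$ for the set of characters of order $p$ and conductor at most $X$. Its size is asymptotic to a positive constant times $X$ \cite{Maki}.

\subsection{Covering by grids}

\begin{lem}
\label{lem:cover}
There is a collection of grids whose characters $\chi_x$ are distinct members of $\mathfrak{X}(X)$ and account for all but $O(\epsilon^cX) + o(X)$ of this set, where $c > 0$ and the implicit constant do not depend on $\epsilon$. Each grid in the collection has the following properties:
\begin{enumerate}
\item We have $|S| \le 3\log\log X$, and no member of $\mathscr{E}$ divides $\cond\chi_0$.
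\item There are intervals $I_i = (Y_i, Y_i']$ in $\mathscr{I}$ with $Y_1' \cdots Y_k' \cdot \cond\chi_0 \le X$ so that $P_i$ is the set of all $\fq$ that lie over a silent prime in $I_i$ and have prescribed values of $\psi_\fq(\Frob_v)$ for $v \in S$.
\item We have $|P_i| \ge Y_i(\log X)^{-O(1)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $f(n)$ for the number of characters of order dividing $p$ and conductor $n$, and write $s(n)$ for the number of silent primes above $X^\epsilon$ that divide $n$. The standard upper bound for sums of nonnegative multiplicative functions \cite[Theorem 01]{HT} gives
\[\sum_{n \le X} f(n)2^{-s(n)} \ll \frac{X}{\log X}\exp\Big(\sum_{q \le X} \frac{f(q)2^{-s(q)}}{q}\Big) \ll \epsilon^cX\]
for large $X$, with $c = (p-1)/(2[F:\QQ])$. So $O(\epsilon^cX)$ characters have $s(\cond\chi) < k$. We discard these, along with four sets of size $o(X)$:
\begin{itemize}
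\item The characters ramified at more than $2\log\log X$ primes. The same upper bound, with weight $2$ at every prime, shows that there are $O(X(\log X)^{1 - 2\log 2})$ of them.
\item The characters ramified at two primes from one interval of $\mathscr{I}$. There are $O\big(X\sum_I(\sum_{q \in I} q^{-1})^2\big) = O(X/\log^2X)$ of them.
\item The characters of conductor greater than $(1 + 1/\log X)^{-k}X$.
\item The characters whose conductor is a multiple of some $N \in \mathscr{E}$. There are $O\big(X\sum_{N \in \mathscr{E}} N^{-1/2}\big)$ of them.
\end{itemize}

Given a remaining character, remove its components at its $k$ largest silent primes. Call the result $\chi_0$, and call the intervals containing these primes $I_1 < \dots < I_k$. Every silent prime ramified in $\chi_0$ lies below $I_1$. Now let the removed components vary over all $\fq$ above the silent primes in these intervals. The resulting box of characters lies in $\mathfrak{X}(X)$. Distinct boxes are disjoint, since $\chi_0$ and the $I_i$ can be recovered from any member.

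By the Chebotarev density theorem for $F$, the $i^{th}$ side of a box has size $\gg Y_i/\log^2X$. Split each side into at most $p^{|S|}$ classes according to the values $\psi_\fq(\Frob_v)$ with $v \in S$, and discard the classes of relative size less than $p^{-|S|}/\log X$. This loses a proportion at most $k/\log X$ of the box. The products of the remaining classes are the grids we want.
\end{proof}

\subsection{From cubes to grids}
For $j \ge 1$, put
\[r_j(\chi) = \dim\, \varpi^{j-1}\Sha^2(T_\chi)\big/\varpi^j\Sha^2(T_\chi).\]

\begin{prop}
\label{prop:step}
Uniformly over the grids of Lemma \ref{lem:cover}, we have
\[\big|\{x \in P : r_{k+1}(\chi_x) > 0\}\big| \le \frac{p^{\delta_k - u}}{p-1}\,\big|\{x \in P : r_k(\chi_x) > 0\}\big| + o(|P|)\]
as $X$ tends to infinity.
\end{prop}

\begin{proof}
Partition $P$ according to the values of the matrices $\Phi_U(x_U)$ with $U \subsetneq [k]$. Since $b \le a \ll \log\log X$, there are at most $\exp(O((\log\log X)^2))$ cells. Take $\Omega$ to be one of them, and write $e(t) = \exp(2\pi it/p)$. We claim that, if $(\lambda, w)$ is not degenerate, then
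\begin{equation}
\label{eq:cancel}
\Big|\sum_{x \in \Omega} e\big(\lambda\,\Phi_{[k]}(x)\,w\big)\Big| \ll \eta^{1/2^k}|P|.
\end{equation}

The indicator function of $\Omega$ is a product $f_1 \cdots f_k$, where $f_i$ is the indicator function of the conditions on the $\Phi_U$ with $i \notin U$. So $f_i$ does not depend on $x_i$. Fix $x_k$, remove $f_1, \dots, f_{k-1}$ by applying Cauchy's inequality once in each of the first $k-1$ variables, and average over $x_k$. This is the box norm inequality of \cite{BNS} and \cite[Appendix B]{GT}. It bounds the $2^{k-1}$-th power of the left side of \eqref{eq:cancel} by $|P|^{2^{k-1}}$ times the average of
\begin{equation}
\label{eq:inner}
\Big(\prod_{\text{vertices}} f_k\Big) \cdot \frac{1}{|P_k|}\,\Big|\sum_{x_k \in P_k} e\Big(\lambda\big(\partial_{[k-1]}\Phi_{[k]}\big)(x_k)\,w\Big)\Big|
\end{equation}
over all cubes $(x_i, x_i')_{i < k}$. For $k = 1$ there is nothing to remove.

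We bound \eqref{eq:inner} trivially if some $x_i$ and $x_i'$ lie over the same rational prime, or if one of them divides a member of $\mathscr{E}$. Such cubes make up a proportion $O(X^{-\epsilon/2})$. Consider any other cube on whose vertices $f_k$ equals $1$. The $\Phi_U$ with $U \subseteq [k-1]$ are constant on it, so Proposition \ref{prop:cube} applies. The sum in \eqref{eq:inner} then has the same absolute value as
\[\sum_{\fq \in P_k} e\big(\theta(\Frob_\fq)\big).\]

By \eqref{eq:kummer}, we can detect the conditions defining $P_k$ with the characters $e(\kappa_n)$, where $n$ runs over products of primes of $S$ modulo $p^{th}$ powers. It is therefore enough to bound, for each such $n$, the sum of $e(\theta + \kappa_n)$ over all $\fq$ above the silent primes in $I_k$. Define $\Theta$ on $\Gal(E(n^{1/p})/F_0)$ to equal $e(\theta + \kappa_n)$ over $\gamma$ and to vanish elsewhere. Translation by $\xi$ multiplies $\Theta$ by a nontrivial root of unity, so $\Theta$ has mean zero. The field $E(n^{1/p})$ is unramified outside $S''$, so it satisfies the hypotheses of Proposition \ref{prop:cheb} by Lemma \ref{lem:cover} and our choice of cube. Each $\fq$ splits completely in $F_0$, and the proposition bounds our sum by $O(\eta Y_k)$. So \eqref{eq:inner} is at most $\eta(\log X)^{O(1)}$, and \eqref{eq:cancel} follows.

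By \eqref{eq:poly}, the matrix $\Phi(x)$ is constant modulo $\varpi^k$ on $\Omega$. Take $\mathcal{A}$ and $\mathcal{B}$ to be the reductions modulo $\varpi$ of the left and right kernels of this constant matrix. For $\lambda \in \mathcal{A}$ and $w \in \mathcal{B}$, choose lifts $\hat\lambda$ and $\hat{w}$ modulo $\varpi^{k+1}$ that lie in these kernels modulo $\varpi^k$, and define
\[(\lambda, w)_x = \varpi^{-k}\,\hat\lambda\,\Phi(x)\,\hat{w} \in \FF_p.\]
This does not depend on the lifts. Putting $\Phi(x)$ in diagonal form, we see that
\[\dim\mathcal{A} = r_k(\chi_x), \qquad \dim\mathcal{B} = r_k(\chi_x) + a - b,\]
and that the left kernel of this pairing has dimension $r_{k+1}(\chi_x)$. Hence
\[p^{r_{k+1}(\chi_x)} - 1 = \frac{1}{|\mathcal{B}|}\sum_{0 \ne \lambda \in \mathcal{A}}\ \sum_{w \in \mathcal{B}} e\big((\lambda, w)_x\big).\]

On $\Omega$, the value $(\lambda, w)_x$ differs from $\lambda\Phi_{[k]}(x)w$ by a constant. We sum the last identity over $\Omega$, using Lemma \ref{lem:degen} for the degenerate pairs and \eqref{eq:cancel} for the rest. As $a - b \ge u$, we get
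\[(p-1)\cdot\big|\{x \in \Omega : r_{k+1}(\chi_x) > 0\}\big| \le p^{\delta_k - u}|\Omega| + O\big(p^b\eta^{1/2^k}|P|\big).\]
If $r_k$ vanishes on $\Omega$, so does $r_{k+1}$. Summing over the other cells gives the proposition, since the total error is $\exp(O((\log\log X)^2))\,\eta^{1/2^k}|P| = o(|P|)$.
\end{proof}

\section{Proofs of the main theorems}
\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Write $d_k$ for the upper density of the set of $\chi$ with $r_k(\chi) > 0$. We sum Proposition \ref{prop:step} over the grids of Lemma \ref{lem:cover}, let $X$ tend to infinity, and then let $\epsilon$ tend to zero. This gives
\[d_{k+1} \le \frac{p^{\delta_k - u}}{p-1}\,d_k \quad\text{for all } k \ge 1.\]
We have $d_1 \le 1$ and $\delta_1 + \dots + \delta_k \le h(k+1)/2$, so $d_{k+1} \le p^{h/2}\varrho^k$. The condition $r_{k+1}(\chi) > 0$ is equivalent to $\varpi^k\Sha^2(T_\chi) \ne 0$.
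\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every $T(j)$ is admissible. Given $\chi$, take $\Sigma$ as in the introduction, and put $N_j = (T(j)_\chi)^*$. By Poitou--Tate duality, $\Sha^2(T(j)_\chi)$ is the Pontryagin dual of
\[\Sha^1(N_j) = \ker\Big(H^1(G_\Sigma, N_j) \to \bigoplus_{v \in \Sigma} H^1(G_v, N_j)\Big).\]

For $v \in \Sigma$, write $H_v$ for the subgroup of $G_v$ fixing $\mu_{p^\infty}$. The quotient $G_v/H_v$ is infinite and procyclic; choose a generator $g_v$. We claim that there are a finite set of integers $J_0$ and a constant $c \ge 1$, both independent of $\chi$, so that
\begin{equation}
\label{eq:local}
\varpi^c \cdot H^1\big(G_v/H_v,\, N_j^{H_v}\big) = 0 \quad\text{for } v \in \Sigma \text{ and } j \notin J_0.
\end{equation}
If $v$ is outside $S_0$, then inertia at $v$ lies in $H_v$ and acts on $N_j$ through a nontrivial character of order $p$. In this case, $\varpi$ kills $N_j^{H_v}$. For $v \in S_0$, the group in \eqref{eq:local} embeds in the cokernel of $g_v - 1$ on $N_j^{H_v} = N_0^{H_v}(-j)$. For all but finitely many $j$, this operator is surjective on the maximal divisible submodule. The quotient by that submodule is finite, and its exponent does not depend on $j$. Since there are finitely many possibilities for $\chi|_{G_v}$, the claim follows.

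Take $m$ to be large, and put $k = m(p-1)$. Choose a set $J$ of representatives for the integers modulo $(p-1)p^{m-1}$ that avoids $J_0$. Suppose $\Sha^2(T(j)_\chi)$ is infinite for some $j$, and take $j' \in J$ to be the representative of $j$. A choice of generator of $\Z_p(1)$ identifies $N_j$ with $N_{j'}$ as a module for each $H_v$, and it identifies $N_j[\varpi^k]$ with $N_{j'}[\varpi^k]$ as a module for $G_\Sigma$. Neither $N_j$ nor $N_{j'}$ has nonzero $G_\Sigma$-invariants, so
\[H^1(G_\Sigma, N_j)[\varpi^k] \cong H^1\big(G_\Sigma, N_j[\varpi^k]\big) \cong H^1(G_\Sigma, N_{j'})[\varpi^k].\]

Being infinite and cofinitely generated, $\Sha^1(N_j)$ contains a class with annihilator $(\varpi^k)$. The corresponding class in $H^1(G_\Sigma, N_{j'})$ has the same annihilator and vanishes on each $H_v$. By \eqref{eq:local}, multiplying it by $\varpi^c$ puts it in $\Sha^1(N_{j'})$. We conclude that
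\[\varpi^{k-c-1}\,\Sha^2\big(T(j')_\chi\big) \ne 0.\]

We now apply Theorem \ref{thm:decay} to each $T(j')$ with $j' \in J$. The set of $\chi$ for which some $\Sha^2(T(j)_\chi)$ is infinite has upper density at most
\[p^m \cdot p^{(\dim W)/2} \cdot (p-1)^{c + 1 -m(p-1)}.\]
For every odd $p$, we have $(p-1)^{p-1} > p$. This bound thus tends to zero as $m$ grows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:AV}]
We first show that $T_pA$ is a direct sum of admissible representations in the second case. For all but finitely many $p$, the image of $\Z_p[G_\QQ]$ in $\End T_pA$ is the full commutant of $\End A$, by a theorem of Faltings \cite[Th\'eor\`eme 2.7]{Del}. After excluding finitely many more $p$, this commutant is a product of matrix algebras over unramified extensions of $\Z_p$. So $T_pA$ is a direct sum of representations with irreducible reduction. If $\ell \ne p$ is a good prime of $A_0$ where the quadratic character ramifies, then some element of the inertia group at $\ell$ acts on $T_pA$ as $-1$ and fixes $\mu_p$. Each summand is therefore admissible.

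In both cases, then, Theorem \ref{thm:main} shows that $\Sha^2(T_pA(j)_\chi)$ is finite for all $j$ when $\chi$ lies in a set of density one. Each field $K$ is cut out by $p-1$ characters $\chi$, all of the same conductor, and $V_pA^K$ is isomorphic to $(T_pA)_\chi \otimes \QQ_p$ for any of them.

It remains to show that $H^2(\QQ_v, V_pA^K(j))$ vanishes for all $v$ when $j \ne 0, 1$. By local duality and the existence of a polarization, this group is dual to $H^0(\QQ_v, V_pA^K(-j))$. The Tate module of an abelian variety over $\QQ_v$ can contain $\QQ_p(j)$ only for $j = 0, 1$. For $v \ne p$, this holds because its Frobenius weights lie in $\{-2, -1, 0\}$, and for $v = p$ it follows from the Hodge--Tate decomposition. Finally, the Gysin sequence and the Weil bounds show that the vanishing of $H^2(G_\Sigma, V_pA^K(j))$ does not depend on the choice of $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:def}]
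Take $m$ to be large, and put $k = m(p-1)$. Up to equivalence, a lift of $W$ modulo $p^i$ has at most $|H^1(G_{S_0}, \End W)|$ lifts modulo $p^{i+1}$. So we can choose at most $|H^1(G_{S_0}, \End W)|^m$ lifts over $\Z_p$ so that every lift $T'$ is isomorphic modulo $p^m$ to one of them, say $T''$.

Suppose $\Sha^2(T'_\chi)$ is infinite. As $G_\Sigma$ has $p$-cohomological dimension at most two, $H^2(G_\Sigma, T'_\chi)/\varpi^k$ depends only on $T'$ modulo $p^m$. It follows that $\varpi^{k-1}H^2(G_\Sigma, T''_\chi)$ is nonzero. By local duality, $H^2(\QQ_v, T''_\chi)$ is zero for $v \in S_0$ and is killed by $\varpi$ for the other $v \in \Sigma$. So $\varpi^{k-2}\Sha^2(T''_\chi)$ is nonzero.

By Theorem \ref{thm:decay}, the set of $\chi$ for which this happens for one of our chosen lifts has upper density at most
\[p^{h/2}\varrho^{-2}\Big(\big|H^1(G_{S_0}, \End W)\big| \cdot \varrho^{p-1}\Big)^m.\]
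Our hypothesis makes this tend to zero as $m$ grows.
\end{proof}

\end{document}
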